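\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\kk}{\mathbf k}
\newcommand{\nn}{\mathbf n}
\newcommand{\bb}{\mathfrak b}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sign}{sign}
\title{Curvature Estimates for the Allen--Cahn Flow\\ at Arbitrary Multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

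\begin{abstract}
We prove a curvature estimate for the parabolic Allen--Cahn equation that assumes only a bound on the energy. In every dimension, and whatever the multiplicity of the limit, the second fundamental form of the transition layers is bounded in weak $L^1$, uniformly in $\e$. The exponent is optimal. Outside a set of area $O(1/K)$, the layers lie on graphs with mean curvature at most $K$. The proof combines a Newtonian potential for the stress-energy tensor, a counting function that separates clustered layers, and excess decay on a single sheet. As an application, the velocities and second fundamental forms of the layers always converge in measure to those of the limit Brakke flow.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the parabolic Allen--Cahn equation
\begin{align}\label{AC}
\partial_tu^\e=\Delta u^\e-\frac{W'(u^\e)}{\e^2},\qquad W(u)=\frac{(1-u^2)^2}{2},
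\end{align}
and its energy measures
\[
d\mu^\e_t=\left(\frac{\e|\nabla u^\e|^2}{2}+\frac{W(u^\e)}{\e}\right)dx .
\]
The equation describes a phase boundary of thickness $\e$ which, as $\e\to0$, moves by mean curvature. Beyond singularities this was proved by Evans--Soner--Souganidis \cite{ESS} for the level set flow, and by Ilmanen \cite{Ilm} and Soner \cite{Son} for the weak flow of Brakke \cite{Bra}. Tonegawa \cite{Ton} showed that the density of the limit is an integer multiple of the energy $\alpha=4/3$ of one layer. The integer can be larger than one \cite{BS}.

These results say nothing about the curvature of the layers. Bounds independent of $\e$ are known in two situations. The first is that of a single layer. It was treated by Caffarelli--C\'ordoba \cite{CC} and K.~Wang \cite{W1} in the elliptic case, and by Nguyen--Wang \cite{NW,NW2}, whose analogue of Brakke's theorem gives uniform $C^{2,\gamma}$ estimates for \eqref{AC} near a plane of unit density. The second is that of stable stationary solutions; see Wang--Wei \cite{WW}, Chodosh--Mantoulidis \cite{CM} and the recent work \cite{LLW}. A general flow is in neither situation. Its layers may cluster, attract each other, cross, and be joined by arbitrarily many necks. Even for smooth mean curvature flow, the multiplicity one theorem of Bamler--Kleiner \cite{BK} concerns surfaces in $\R^3$.

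At higher multiplicity the known results describe the limit rather than the layers. They include integrality under a diffuse Willmore bound \cite{RS,Wil}, second order rectifiability \cite{Men}, parabolic rectifiability \cite{LW}, and almost everywhere regularity in the stationary case \cite{OAI}.

The main theorem of this paper is a uniform curvature estimate with no assumption on multiplicity, stability, topology or the sign of the discrepancy. Let $n\ge2$ and $P_r=B_r\times(-r^2,r^2)\subset\R^{n+1}\times\R$. Our standing hypothesis is
\begin{align}\label{hyp}
u^\e:P_2\to(-1,1)\ \text{ solves \eqref{AC}},\qquad \e\le1,\qquad \sup_t\mu^\e_t(B_2)\le\Lambda .
\end{align}
We write $M_{t,s}=\{u^\e(\cdot,t)=s\}$, which is smooth for almost every $(t,s)$, and $A^\e$ for its vector valued second fundamental form.

\begin{theorem}\label{Main}
Assume \eqref{hyp} and let $b\in(0,1)$. There is a function $\Gamma(t,s)\geq0$ with
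\[
\int_{-1}^1\int_{-1+b}^{1-b}\Gamma\,ds\,dt\le C(n,\Lambda,b)
\]
such that, for almost every $(t,s)$ in this range and every $K>0$,
\[
\HH^n\big(\{x\in M_{t,s}\cap B_1:|A^\e|>K\}\big)\le\frac{\Gamma(t,s)}{K}.
\]
In particular, for every $p\in(0,1)$,
\[
\iint_{P_1\cap\{|u^\e|\le1-b\}}|A^\e|^p\,\e|\nabla u^\e|^2\,dx\,dt\le C(n,\Lambda,b,p).
\]
\end{theorem}

\begin{remark}
The rate $1/K$ cannot be improved. If $u$ is the planar saddle solution of \cite{DFP}, the static solutions $u(x_1/\e,x_2/\e)$ satisfy \eqref{hyp}, and an interval of their level sets has $|A^\e|>c/\e$ on a set of area $c\e$. So there is no uniform $L^p$ bound for $p>1$. We do not decide the case $p=1$. For curves in the plane, Theorem \ref{Main} follows by adding a variable.
\end{remark}

The proof also yields a graphical description of the layers. It takes the place of the regularity theorem of \cite{NW} when the density is arbitrary.

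\begin{theorem}\label{Graphs}
In the setting of Theorem \ref{Main}, the following holds for almost every $(t,s)$ and every $K\in[1,1/\e]$. Up to a set of area at most $\Gamma(t,s)/K$, the set $M_{t,s}\cap B_1$ is covered by at most $CK^n$ graphs. Each is defined over an $n$-disc of radius between $1/K$ and $C/K$, has slope at most $1$, and has weak mean curvature bounded by $K$.
\end{theorem}

By elliptic regularity these graphs satisfy interior $W^{2,p}$ estimates for every $p<\infty$, independently of $\e$.

As an application we show that the convergence to Brakke flow holds to second order. Let $\e\to0$ along a sequence satisfying \eqref{hyp}, with $\mu^\e_t\to\mu_t$. For almost every $t$, the limit has a normal $\pm\nu$, a mean curvature vector $H$ and, by \cite{Men}, an approximate second fundamental form $A$. Let $\nu^\e=\nabla u^\e/|\nabla u^\e|$, and let $V^\e=-\partial_tu^\e\,\nabla u^\e/|\nabla u^\e|^2$ be the velocity of the level sets.

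\begin{theorem}[Strong convergence at any multiplicity]\label{Strong}
For every bounded continuous function $\Psi$ that vanishes for $(x,t)$ outside a compact subset of $P_1$,
\[
\iint\Psi(x,t,\nu^\e\otimes\nu^\e,V^\e,A^\e)\,\e|\nabla u^\e|^2dx\,dt\longrightarrow\iint\Psi(x,t,\nu\otimes\nu,H,A)\,d\mu_t\,dt .
\]
Moreover, every weak limit of $\e|\partial_tu^\e|^2dx\,dt$ in $P_1$ has the form $|H|^2d\mu_tdt+D$, where $D\ge0$ is singular with respect to $d\mu_tdt$.
\end{theorem}

Thus, outside a set of vanishing energy, each layer in a cluster has the velocity and curvature of the limit. The last assertion says that Brakke's inequality for the limit is an equality up to a singular measure. Unlike the strong convergence theorem of \cite{NW} for mean convex data, Theorem \ref{Strong} does not assert that the multiplicity is one, which is false in this generality.

Section \ref{sPre} fixes notation. Section \ref{sStat} states the main technical result, the sheet separation theorem, and outlines the argument. Section \ref{sEn} contains the energy estimates and Section \ref{sRig} a rigidity theorem. These are used in Section \ref{sSep} to separate the sheets. Section \ref{sLip} treats a single sheet. Theorems \ref{Main} and \ref{Graphs} are proved in Section \ref{sCurv}, and Theorem \ref{Strong} in Section \ref{sStrong}. The Appendix contains the basic a priori estimates.

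\section{Preliminaries and notations}\label{sPre}

Points are written $x=(\hat x,z)\in\R^n\times\R$. We denote by $\kk$ the vertical unit vector, by $\pi(x)=\hat x$ the projection, and by $\hat B_r$ balls in $\R^n$. A hat on a vector denotes its horizontal part. Constants $C,c>0$ depend only on $n,\Lambda,b$ unless indicated otherwise. We use the monotonicity formula, Allard's compactness theorem and the constancy theorem for varifolds as in \cite{All,Sim}.

We drop the superscript $\e$ and use the following quantities.
\begin{enumerate}[(i)]
\item The energy density and the discrepancy,
\[
e=\frac{\e|\nabla u|^2}2+\frac{W(u)}\e,\qquad d\mu=e\,dx,\qquad \xi=\frac{\e|\nabla u|^2}2-\frac{W(u)}\e .
\]
\item The function $f=\e\Delta u-W'(u)/\e=\e\,\partial_tu$, and the Willmore term $\mathcal W(B)=\int_Bf^2/\e$.
\item The tensor $S=\e\nabla u\otimes\nabla u$ and the stress-energy tensor $T=eI-S$, for which
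\[
F:=\Div T=-f\nabla u=\e|\nabla u|^2V .
\]
\item The tensor $\tilde S=S-\frac\xi nI$. It satisfies $\tr\tilde S=e-\xi/n$ and $T=(\tr\tilde S)I-\tilde S$.
\item A \emph{potential} is a smooth function $U$ with $\Delta U=\tr\tilde S$. Given one, we set $E=\nabla U$ and $R=D^2U-\tilde S$, and define the \emph{interaction measure}
\[
dm=\left(|R|^2+e|\xi|+f^2/\e\right)dx .
\]
\end{enumerate}
Differentiating $\xi$ in the direction $\nu$ shows that the mean curvature vector of a level set is
\begin{align}\label{HV}
H=V+\frac{\partial_\nu\xi}{\e|\nabla u|^2}\,\nu .
\end{align}
The next lemma is proved in the Appendix.

\begin{lemma}\label{Basic}
Assume \eqref{hyp}.
\begin{enumerate}[(a)]
\item In $P_{7/4}$ we have $\e^k|\nabla^ku|\le C_k$ and $\xi\le C\e$.
\item We have $\mu_t(B_{3/2}\cap B_\rho(x))\le C\rho^n$ for all balls and $|t|\le9/4$, and $\iint_{P_{3/2}}f^2/\e\le C$.
\item If $\Omega\subset P_{3/2}$ and $\Omega'$ is its parabolic $c\e$-neighbourhood, then
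\[
\iint_{\Omega\cap\{|u|\le1-b\}}|\nabla\xi|\le C\iint_{\Omega'}e|\xi| .
\]
\item At each time, for $0<b'\le1/4$ and $\zeta\in C_c^1(B_2)$,
\[
\int_{\{|u|\ge1-b'\}}\zeta^2\e|\nabla u|^2\le8b'\int\zeta^2d\mu+\e^2\int\left(\zeta^2f^2/\e+4|\nabla\zeta|^2e\right).
\]
\end{enumerate}
\end{lemma}

A \emph{slice} in a ball $B$ is a function $x\mapsto u(x_0+rx,t)$, possibly composed with a rotation, where $\e\le r\le1$, $|t|<2$ and $x_0+rB\subset B_{4/3}$. Its parameter $\e/r$ is again called $\e$, and $f,V,\dots$ are defined by the spatial formulas in (ii) and (iii). Slices satisfy (a), (d) and the density bound in (b) with uniform constants. Under the rescaling, the first two terms of $m$ are multiplied by $r^{1-n}$ and the third by $r^{2-n}\le r^{1-n}$.

For $|s|\le1-b$ let $M_s=\{u=s\}$ and $M^\reg_s=M_s\cap\{\e|\nabla u|\ge b/2\}$. A ball of radius $c\e$ centred on $M_s^\reg$ has energy at least $c\e^n$, and $M_s$ is a graph of small slope in it. Hence
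\begin{align}\label{regular}
\HH^n(M_s^\reg\cap B_\rho(x))\le C\rho^n,\qquad |A|\le C/\e\ \text{ on }M^\reg_s .
\end{align}
On $M_s\setminus M_s^\reg$ we have $e|\xi|\ge c\e^{-2}$. Since $|A||\nabla u|\le|D^2u|$, the coarea formula gives
\begin{align}\label{irregular}
\int_{-1+b}^{1-b}\int_{B\cap M_s\setminus M_s^\reg}\left(\e^{-1}+|A|\right)d\HH^n\,ds\le C\int_Be|\xi| .
\end{align}

\section{Statement of Sheet Separation}\label{sStat}

A \emph{sheet} is a smooth hypersurface with boundary $\Sigma$, properly embedded in $B_8$, with $\HH^n(\Sigma\cap B_\rho(x))\le C\rho^n$ for all balls. Its first variation is bounded by the measure
\[
\sigma=|H|\,\HH^n\llcorner\Sigma+\HH^{n-1}\llcorner\partial\Sigma .
\]
The following theorem cuts a flat cluster of layers into sheets of unit density. The size of the cut does not depend on how close the layers are to one another.

\begin{theorem}[Sheet Separation]\label{Sep}
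There are constants $C$ and $Q\in\mathbb N$ with the following property. Let $u_i$ be slices in $B_{10}$ with potentials, and let $M_i=\{u_i=s_i\}$ for regular values $|s_i|\le1-b$. Suppose that
\begin{align}\label{small}
\e_i+m_i(B_{10})+\int_{B_{10}}\left(z^2e_i+\e_i|\hat\nabla u_i|^2\right)dx+\int_{M_i^\reg\cap B_8}|H|\,d\HH^n\longrightarrow0 .
\end{align}
Then for large $i$ there are disjoint sheets $\Sigma_i^0,\dots,\Sigma_i^Q\subset M_i^\reg$ such that
\begin{align}\label{cut}
\HH^n\Big(M_i^\reg\cap B_8\setminus\bigcup_k\Sigma^k_i\Big)+\sum_k\HH^{n-1}(\partial\Sigma_i^k)\le Cm_i(B_{10}).
\end{align}
For each $k$, every subsequential varifold limit of $\Sigma_i^k$ is either zero or the disc $\hat B_8\times\{0\}$ with multiplicity one.
\end{theorem}

Here is an overview of the proof of Theorem \ref{Main}.
\begin{enumerate}[(i)]
\item The expression $(\Delta U)^2-|D^2U|^2$ is a divergence, and it vanishes on matrices of rank one. This bounds the total mass of $m$, although $\tilde S$ is not bounded in $L^2$. The mechanism is that of compensated compactness \cite{Tar}, and is related to Serre's work on divergence-free positive tensors \cite{Ser}. For stationary solutions in the plane there is an exact potential, with $R=0$, which was used in \cite{W2}.
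\item Where $m(B_\rho)$ is small compared with $\rho^{n-1}$, the energy is close to a union of parallel planes. So the points where this fails at some scale can be removed by cutting along a set of $(n-1)$-measure at most $Cm$.
\item At a remaining point we count, scale by scale, the layers lying above it. The count is locally constant and distinguishes the layers. This proves Theorem \ref{Sep}.
\item On a single sheet we prove a Calder\'on--Zygmund inequality, which bounds $A$ in weak $L^1$ by $\sigma$. This step is a quantitative form, at unit density, of Menne's proof of second order rectifiability \cite{Men}.
\end{enumerate}

\section{Energy Estimates}\label{sEn}

\subsection{Integral identities}

For a symmetric matrix $N$ put $J(N)=(\tr N)^2-|N|^2$.

\begin{lemma}
Let $N$ be a smooth symmetric matrix field and $F_N=\Div((\tr N)I-N)$. Let $\Delta U=\tr N$, $E=\nabla U$ and $R=D^2U-N$. Then for $\psi\in C_c^\infty$,
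\begin{align}
\int\psi J(D^2U)&=\int D^2\psi(E,E)-\Delta\psi|E|^2\label{id1}\\
&=\int\psi\left(J(N)+|R|^2\right)+2R(\nabla\psi,E)+2\psi F_N\cdot E,\label{id2}\\
\int\psi\left(J(N)+|R|^2\right)&=\int D^2\psi(E,E)+2N(\nabla\psi,E)-2\psi F_N\cdot E .\label{id3}
\end{align}
\end{lemma}
\begin{proof}
The first identity follows from $J(D^2U)=\partial_i\partial_j(U_iU_j)-\Delta|\nabla U|^2$. Since $\tr R=0$, we have $J(D^2U)=J(N)+|R|^2-2D^2U:R$. Integrating the last term by parts and using $\Div R=F_N$ gives \eqref{id2}. For \eqref{id3}, substitute $2R(\nabla\psi,E)=\nabla\psi\cdot\nabla|E|^2-2N(\nabla\psi,E)$.
\end{proof}

For a slice, $J(\tilde S)=-2\e|\nabla u|^2\xi+\frac{n+1}n\xi^2$. Since $\xi\le C\e$ and $|\xi|\le e$,
\begin{align}\label{sign}
J(\tilde S)\ge e|\xi|-C\e e,\qquad |J(\tilde S)|\le Ce|\xi|,\qquad \xi^2\le e|\xi| .
\end{align}

We need two bounds for $E$. First, if $|k(x)|\le|x|^{-n}$, $B$ is a ball and $1\le p<\infty$, then
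\begin{align}\label{trace}
\|k*(a\mu\llcorner B)\|_{L^p(B)}\le C(B,p)\|a\|_{L^p(\mu\llcorner B)} .
\end{align}
Indeed, let $k_j$ be the part of $k$ on $\{2^{-j-1}<|x|\le2^{-j}\}$. Then $|k_j|*\mu\le C$ by the density bound, and $\|k_j\|_{L^1}\le C2^{-j}$. By H\"older's inequality $k_j$ contributes at most $C2^{-j/p}\|a\|_{L^p(\mu)}$.

Second, for any potential we have $D^2U\ge-(|R|+|\xi|)I$ and $\Delta U\ge e-|\xi|$. Integrating $\psi|E|^p\Delta U$ by parts, with $\psi\ge0$ and $p\ge2$, gives
\begin{align}\label{Rellich}
\int\psi|E|^pd\mu\le(p+1)\int\psi\left(|R|+|\xi|\right)|E|^p+\int|\nabla\psi||E|^{p+1}.
\end{align}

\subsection{The interaction estimate}

\begin{proposition}\label{Inter}
Let $u$ be a slice in $B$, let $\varphi\in C_c^\infty(B,[0,1])$, and let $U=\Delta^{-1}(\varphi\tr\tilde S)$ be the Newtonian potential. Then
\[
\int_{\R^{n+1}}|D^2U-\varphi\tilde S|^2+\varphi^2e|\xi|\le C(\varphi)\left(1+\mathcal W(B)\right).
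\]
\end{proposition}
\begin{proof}
Call the left hand side $I$; it is finite. Let $N=\varphi\tilde S$, so that $F_N=\varphi F+T\nabla\varphi$. By \eqref{trace} and the decay $|E|\le C|x|^{-n}$ at infinity, $\|E\|_{L^4(\R^{n+1})}\le C$. The computation leading to \eqref{Rellich}, done on the whole space, gives
\[
\int\varphi|E|^2d\mu\le3\int\left(|D^2U-N|+\varphi|\xi|\right)|E|^2\le CI^{1/2}.
\]
Let $\psi\uparrow1$ in \eqref{id3}. Using \eqref{sign}, $|F|^2\le2ef^2/\e$ and $|\nabla\varphi|^2\le C\varphi$, we obtain
\[
I\le C+2\int|F_N||E|\le C+C(1+\mathcal W(B))^{1/2}I^{1/4},
\]
and the estimate follows.
\end{proof}

\section{The rigidity theorem}\label{sRig}

\begin{theorem}\label{Rigid}
Let $u_i$ be slices in $B_{L_i}$, $L_i\to\infty$, with potentials such that $m_i(B_L)\to0$ for every $L$. After passing to a subsequence and rotating, there is a finite measure $\lambda$ on $\R$ such that
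\[
\mu_i\to\mu=d\hat x\,d\lambda(z),\qquad S_i\,dx\to\kk\otimes\kk\,\mu .
\]
If $\e_i\to0$, then $\lambda=\alpha\sum_k\delta_{z_k}$ for finitely many $z_k$, not necessarily distinct. If $\e_i\to\e_\infty>0$ and $|u_i(0)|\le1-b$, then $u_i\to\tanh((\pm z+c)/\e_\infty)$ smoothly for some $c\in\R$.
\end{theorem}
\begin{proof}
We have $R_i\to0$ and $\xi_i\to0$ in $L^2_{loc}$, and $D^2U_i$ is bounded in $L^1_{loc}$. After subtracting affine functions, $U_i\to U$ in $W^{1,1}_{loc}$. On each ball, $U_i$ is the sum of a Newtonian potential and a harmonic function. So \eqref{trace} bounds $E_i$ in $L^p_{loc}$ for all $p<\infty$, and $E_i\to\nabla U$ in these spaces. The limit $D^2U=\lim S_i\,dx$ is nonnegative. Thus $U$ is convex and $\mu=\Delta U$.

By \eqref{Rellich}, $E_i$ is locally bounded in $L^2(\mu_i)$, so $F_i\cdot E_i\to0$ in $L^1_{loc}$. Hence \eqref{id2} tends to zero, and the right hand side of \eqref{id1} vanishes for $U$. If $U^\rho$ are the mollifications of $U$, it follows that $J(D^2U^\rho)\to0$ in $L^1_{loc}$ as $\rho\to0$. The same is then true of each principal $2\times2$ minor of $D^2U^\rho$, since these are nonnegative.

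Suppose that $U$ had three subgradients spanning a triangle, which we take parallel to the $(x_1,x_2)$-plane. The functions $U^\rho$ lie above the three corresponding affine functions and are locally uniformly bounded. So, for bounded values of the other variables, $(\partial_1U^\rho,\partial_2U^\rho)$ maps a fixed disc onto a set containing a fixed smaller triangle. This contradicts the convergence of the minors to zero. All subgradients of $U$ therefore lie on a line, which proves the first assertion.

If $\e_i\to\e_\infty>0$, the $u_i$ subconverge smoothly to a function with $\e_\infty|\nabla u|=1-u^2$. Then $\e_\infty\tanh^{-1}u$ is an entire smooth function with gradient of length one, and so it is affine.

Let $\e_i\to0$. Along a subsequence, for almost all $z_1<z_2$ and almost all $\hat x\in\hat B_1$, the following hold on the segment $\{\hat x\}\times[z_1,z_2]$. At its endpoints, $E_i\to\nabla U$ and $|u_i|\to1$. Along it, $\int(|R_i|+|\xi_i|+\e_i|\hat\nabla u_i|^2)\,dz\to0$. Integrating $\partial_z^2U_i$ along the segment gives
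\[
\int\e_i(\partial_zu_i)^2dz\to\lambda((z_1,z_2)).
\]
The function $\e_i^2(\partial_zu_i)^2-(1-u_i^2)^2$ has Lipschitz constant $C/\e_i$ and $L^1$ norm $o(\e_i)$ on the segment, so it tends to zero uniformly. For fixed small $b'$, each component of $\{|u_i|<1-b'\}$ is thus a monotone transition, and contributes $\alpha+O(b')+o(1)$ to the integral. By Lemma \ref{Basic}(d) and Fatou's lemma, we can choose $\hat x$ so that the rest of the segment contributes $O(b')$ along a subsequence. Letting $b'\to0$ gives $\lambda((z_1,z_2))\in\alpha\mathbb Z$.
\end{proof}

\section{Separation of the sheets}\label{sSep}

This section proves Theorem \ref{Sep}. We often omit the index $i$.

\subsection{The counting function}

Fix a smooth radial nonincreasing function $\chi\geq0$ supported in $B_1$. Put $\bar\chi(z)=\int\chi(\hat x,z)\,d\hat x$, and normalise so that $\bar\chi(0)=1$. Let
\[
\Theta(x,\rho)=\frac1{\alpha\rho^n}\int\chi\Big(\frac{y-x}\rho\Big)d\mu(y),
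\]
and let $Q$ be an integer upper bound for $\Theta$, given by Lemma \ref{Basic}(b). Put $\bb(z)=-z\bar\chi'(z)$ for $z\ge0$ and $\bb(z)=0$ for $z<0$. Then $\bb\ge0$ and $\int_0^\infty\bb\,dz/z=1$. Choose $\delta>0$ so small that $\int_0^\infty(\bb-\delta)_+dz/z\ge1-\frac1{40Q}$. If exactly $l$ of the numbers $z_k$ are positive, it follows that
\begin{align}\label{count}
\Big(1-\frac1{40Q}\Big)l\le\int_0^\infty\Big(\sum_k\bb(z_k/\rho)-\delta\Big)_+\frac{d\rho}\rho\le l .
\end{align}
Fix also a radial $\zeta\in C_c^\infty(\hat B_1)$ with $\zeta\geq0$ and integral one. For a unit vector $\nn$, with $\pi_\nn$ the projection onto $\nn^\perp$, let
\[
a(x,\rho,\nn)=\frac1{\alpha\rho^n}\int\zeta\Big(\frac{\pi_\nn(y-x)}\rho\Big)\,\bb\Big(\frac{(y-x)\cdot\nn}\rho\Big)d\mu(y).
\]
For a product measure $d\hat x\,d\lambda(z)$ we have
\begin{align}\label{product}
a(0,\rho,\pm\kk)=\frac1\alpha\int\bb(\pm z/\rho)\,d\lambda\le\frac1\alpha\int\bb(|z|/\rho)\,d\lambda=\rho\,\partial_\rho\Theta(0,\rho).
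\end{align}
Choose $L_0\geq1$ so that $\Theta(0,\rho)\ge0.96$ and $a(0,\rho,\pm\kk)\le\delta/2$ for all $\rho\ge L_0$ whenever $\e=1$, $u=\tanh(z+c)$ and $|u(0)|\le1-b$.

Let $\eta>0$ be small. We call $x\in M\cap\bar B_9$ \emph{good} if $m(B_\rho(x))\le\eta\rho^{n-1}$ for all $\rho\in[\e,1]$. As $\eta\to0$, Theorem \ref{Rigid} applies to the rescalings about good points at any scales in $[\e,\eta]$. Hence, for small $\eta$, good points belong to $M^\reg$ and have $\Theta(x,L_0\e)\ge0.95$.

Testing $\Div T=F$ with $\chi((y-x)/\rho)(y-x)$ gives the monotonicity inequality
\[
\partial_\rho\Theta\ge-C\rho^{-n-1}\int_{B_\rho(x)}\xi_+-C\rho^{-n}\int_{B_\rho(x)}|F|\ge-C-C\eta^{1/2}\rho^{-1/2}.
\]
So the negative variation of $\Theta(x,\cdot)$ on $[L_0\e,\eta]$ is at most $C\eta\le0.05$. In particular $\Theta\ge0.9$ there. By \eqref{small}, the heights $|z|$ of good points then tend to zero uniformly as $i\to\infty$.

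By Theorem \ref{Rigid} again, for small $\eta$ and $\rho\in[L_0\e,\eta]$ the matrix $\frac1{\alpha\rho^n}\int\chi(\frac{y-x}\rho)S\,dy$ is close to a matrix of rank one and trace $\Theta$. Its top eigenline therefore depends continuously on $(x,\rho)$. For large $i$ this line is almost vertical at $\rho=\eta$. We orient it upwards there, and continue in $\rho$ to obtain a continuous unit vector $\nn(x,\rho)$.

Write $a(x,\rho)=a(x,\rho,\nn(x,\rho))$. Theorem \ref{Rigid} and \eqref{product} give $a\le\rho\,\partial_\rho\Theta+\delta/2$ for small $\eta$. Consequently
\begin{align}\label{below}
\int_{L_0\e}^r(a(x,\rho)-\delta)_+\frac{d\rho}\rho\le\Theta(x,r)-0.9\qquad\text{for }L_0\e\le r\le\eta .
\end{align}
The \emph{counting function} is
\[
\mathcal N(x)=\int_{L_0\e}^\eta(a(x,\rho)-\delta)_+\frac{d\rho}\rho\in[0,Q].
\]
It is continuous on the set of good points.

\begin{claim}\label{c1}
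There is $\eta=\eta(n,\Lambda,b)>0$ such that, for large $i$, $\mathcal N(x)$ is within $1/10$ of an integer at every good point.
\end{claim}
\begin{proof}[Proof of Claim]
Otherwise there are counterexamples $x$ with $\eta\to0$ and with the quantity in \eqref{small} equal to $o(\eta^{n+2})$. Where $a>\delta$ we have $\rho\,\partial_\rho\Theta>\delta/2$. As a function of $\log\rho$, the quantity $\rho\,\partial_\rho\Theta$ is uniformly Lipschitz and bounded in $L^1$. So $\{a>\delta\}$ is covered by a bounded number of unit intervals in $\log\rho$.

Along a subsequence we can therefore find scales $r_1\ll\dots\ll r_j$, possibly none, at each of which $a>\delta$, such that every other scale with $a>\delta$ is within a bounded factor of one of them. The choice of $L_0$ gives $r_1/\e\to\infty$. At scale $\eta$ the limit is supported on a single plane through $x$, so $r_j/\eta\to0$.

At each of the scales $r_1,\dots,r_j$, Theorem \ref{Rigid} shows that $a$ subconverges locally uniformly to a sum $\sum_k\bb(z_k/\rho)$. By \eqref{count}, the limit of $\mathcal N(x)$ lies in $[(1-\frac1{40Q})l,\,l]$ for an integer $l$. Since $\mathcal N\le Q$ we have $l\le2Q$. The limit is thus within $1/20$ of $l$, a contradiction.
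\end{proof}

From now on $\eta$ is fixed.

\subsection{Cutting out the necks}

By Vitali's lemma, the points of $M\cap\bar B_9$ that are not good are covered by finitely many balls $B_{\rho_j}(x_j)$ with $\sum\rho_j^{n-1}\le Cm(B_{10})$. Let $\phi=\sum\phi_j$, where $\phi_j\geq0$ is a standard cutoff equal to one on $B_{\rho_j}(x_j)$ and supported in $B_{2\rho_j}(x_j)$. By \eqref{regular},
\[
\HH^n(M^\reg\cap\spt\phi)+\int_{M^\reg}|\nabla\phi|\le Cm(B_{10}).
\]
The coarea formula gives a regular value $\vartheta\in(0,1)$ of $\phi|_M$ such that the boundary of $M'=M\cap B_8\cap\{\phi\le\vartheta\}$ has measure at most $Cm(B_{10})$. All points of $M'$ are good. By Claim \ref{c1}, the sets
\[
\Sigma^k=\{x\in M':|\mathcal N(x)-k|\le1/10\},\qquad k=0,\dots,Q,
\]
partition $M'$ into relatively open and closed subsets. So they are sheets, and \eqref{cut} holds.

\subsection{Multiplicity one}

Choose $\eta_i\to0$, and call $x\in M_i'$ \emph{very good} if
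\[
\rho^{1-n}m(B_\rho(x))+\rho^{-n}\int_{B_\rho(x)}\e|\hat\nabla u|^2\le\eta_i\qquad\text{for all }\rho\in[\e,1].
\]
If $\eta_i\to0$ slowly enough, Vitali's lemma and \eqref{small} show that the other points of $M_i'$ have area $o(1)$. At very good points $\nn(x,\rho)\to\kk$ uniformly in $\rho$, and $|\hat\nu(x)|\to0$ by Theorem \ref{Rigid}.

\begin{claim}\label{c2}
For large $i$, two distinct very good points on one vertical line lie in different sheets.
\end{claim}
\begin{proof}[Proof of Claim]
Consider a sequence of such pairs $x$ and $y=x+w\kk$, with $w>0$. Then $w\to0$. Also $w/\e\to\infty$, because the limit at scale $\e$ is strictly monotone in $z$. At scale $w$ about $x$, the energy subconverges to at most $Q$ horizontal planes at heights $z_k$. Let $l_x$, $l_y$ and $\theta$ be the numbers of indices with $z_k>0$, $z_k>1$ and $z_k=1$ respectively. Then $l_x\ge l_y+\theta$.

Fix a large $L$, and split the integrals defining $\mathcal N(x)$ and $\mathcal N(y)$ into three ranges.
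\begin{itemize}
\item For $\rho\ge Lw$ we have $|\nn(x,\rho)-\nn(y,\rho)|+|a(x,\rho)-a(y,\rho)|\le Cw/\rho$. The two contributions differ by at most $C/L$.
\item On $[w/L,Lw]$, as $i\to\infty$ and then $L\to\infty$, \eqref{count} shows that the contribution is at least $l_x-1/40$ for $x$ and at most $l_y$ for $y$.
\item For $\rho\le w/L$ the contribution for $x$ is nonnegative. By \eqref{below}, that for $y$ is at most $\Theta(y,w/L)-0.9$, which tends to $\theta-0.9$.
\end{itemize}
Hence $\liminf(\mathcal N(x)-\mathcal N(y))\ge0.9-1/40>1/5$.
\end{proof}

The first variation of $\Sigma^k_i$ tends to zero. So any limit is a stationary integral varifold supported in $\{z=0\}$, and is an integer multiple of the disc. By Claim \ref{c2}, outside a set of area $o(1)$ the projection $\pi$ is injective on $\Sigma_i^k$, with Jacobian $1-o(1)$. The multiplicity is therefore at most one. This proves Theorem \ref{Sep}.\qed

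\section{Lipschitz approximation and excess decay}\label{sLip}

We call a sheet \emph{$\tau$-flat} if $\sigma(B_8)\le\tau$ and its distance from the multiplicity one disc $\hat B_8\times\{0\}$ is at most $\tau$, in a fixed metric for varifold convergence. Write $\mathbf a(p)=p/\sqrt{1+|p|^2}$ and $\mathcal Mv=\Div\mathbf a(\nabla v)$.

\subsection{Lipschitz approximation}

The following is a version of Allard's lemma \cite{All}.

\begin{lemma}\label{Lip}
There is $\gamma>0$ such that the following holds for $\tau$-flat sheets with $\tau$ small. Let $Y$ be the set of $y\in\Sigma\cap\bar B_6$ such that
\begin{align}\label{defY}
\int_{\Sigma\cap B_\rho(y)}|\hat\nu|^2\le\gamma\rho^n,\qquad\sigma(B_\rho(y))\le\gamma\rho^{n^2/(n+1)}\qquad\text{for all }\rho\le1 .
\end{align}
Then $Y$ lies in the graph of a $1$-Lipschitz function $h$. For closed $Y'\subset Y$, $y\in Y'$ and $\rho\le1/4$,
\begin{align}\label{holes}
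|\hat B_\rho(\hat y)\setminus\pi(Y')|\le C\HH^n(\Sigma\cap B_{5\rho}(y)\setminus Y').
\end{align}
Points of $\Sigma\cap\bar B_6$ satisfying the second condition in \eqref{defY} have $|z|=o(1)$ as $\tau\to0$.
\end{lemma}
\begin{proof}
Since $n^2/(n+1)>n-1$, the second condition excludes boundary points and makes the error in the monotonicity formula integrable. The area ratios at such a point thus lie in $[1-C\gamma,1+C\gamma]$ for all $\rho\le1$. This gives the last assertion. It also shows, by Allard's compactness theorem, that for small $\gamma$ and $y\in Y$ the set $\Sigma\cap B_\rho(y)$ is close after rescaling to the horizontal disc through $y$.

Let $y,y'\in Y$ be at distance $d\le1/4$. The ball $B_{d/4}(y')$ contains area at least $cd^n$, so it must come close to the horizontal plane through $y$. Hence $|z(y)-z(y')|\le|\hat y-\hat y'|$. For $d>1/4$ this inequality holds because the heights are small. We extend to obtain $h$.

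Let $p\in\hat B_\rho(\hat y)$ have distance $d>0$ from $\pi(Y')$, attained at $\hat y'$. Then $\Sigma\cap B_{2d}(y')$ has area at least $cd^n$ over $\hat B_{d/2}(p)$, and this part misses $Y'$. Vitali's lemma gives \eqref{holes}.
\end{proof}

By Vitali's lemma, the points violating the first and the second condition in \eqref{defY} have area at most
\begin{align}\label{badarea}
C\int_\Sigma|\hat\nu|^2\qquad\text{and}\qquad C\sigma(B_8)^{1+1/n},
\end{align}
respectively.

\subsection{Approximation by a graph of bounded mean curvature}

\begin{proposition}\label{Approx}
There is $\tau>0$ with the following property. Let $\Sigma$ be $\tau$-flat and $0<\kappa\le\tau$, and suppose $\int_\Sigma|\hat\nu|^2\le\kappa$ and $\sigma(B_8)\le\tau\kappa$. Let
\[
G=\{x\in\Sigma\cap\bar B_4:\sigma(B_\rho(x))\le\kappa\rho^n\text{ for all }\rho\le2\}.
\]
Then $G\subset Y$, and there is $v\in W^{2,2}_{loc}(\hat B_2)$ with $v=h$ almost everywhere on $\pi(G)\cap\hat B_2$ and
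\[
|\nabla v|\le C\sqrt\kappa,\qquad|\mathcal Mv|\le C\kappa,\qquad\kappa^{-1}\|v-h\|_{L^1(\hat B_2)}+|\hat B_2\setminus\pi(G)|\le C\HH^n(\Sigma\cap B_4\setminus G).
\]
\end{proposition}
\begin{proof}
Vitali's lemma gives
\begin{align}\label{Gsmall}
\HH^n(\Sigma\cap B_4\setminus G)\le C\sigma(B_8)/\kappa\le C\tau .
\end{align}
So every point of $\hat B_3$ is within $o(1)$ of $\pi(G)$ as $\tau\to0$.

\emph{Step 1: excess decay.} Let $\Pi_y$ be the tangential projection at $y$. For $x\in G$ put
\[
\mathcal E(\rho)=\min_\Pi\rho^{-n}\int_{\Sigma\cap B_\rho(x)}|\Pi_y-\Pi|^2,
\]
where the minimum is over hyperplanes. We claim that for suitable small $\theta$ and $\tau$,
\begin{align}\label{decay}
\mathcal E(\theta\rho)\le\theta^{3/2}\mathcal E(\rho)+C\rho^{1-n}\sigma(B_\rho(x))\qquad\text{for }\rho\le2 .
\end{align}
Suppose this fails along a sequence with $\tau\to0$ and $C\to\infty$. Rescale $B_\rho(x)$ to $B_8$ and make the optimal plane horizontal. The area ratios at $x$ tend to one by monotonicity, so the rescaled sheets are $o(1)$-flat. Moreover $\mathcal E:=\int|\hat\nu|^2\to0$ and $\sigma(B_8)=o(\mathcal E)$.

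By \eqref{badarea} and \eqref{holes}, the sets $\Sigma\cap B_6\setminus Y$ and $\hat B_4\setminus\pi(Y)$ have measure $O(\mathcal E)$. Hence $\int_{\hat B_4}|\nabla h|^2\le C\mathcal E$. Vertical variations give $\int\nabla h\cdot\nabla\phi=O(\mathcal E)$ for $\phi\in C_c^1(\hat B_4)$. After subtracting constants, $h/\sqrt{\mathcal E}$ therefore subconverges in $L^2$ to a harmonic function. So there are affine functions $\ell\to0$ with
\[
\int_{Y\cap B_{16\theta}}(z-\ell(\hat y))^2\le(C\theta^{n+4}+o(1))\mathcal E .
\]
The same integral over $\Sigma\cap B_{16\theta}\setminus Y$ is $o(\mathcal E)$. Indeed, the points violating the second condition in \eqref{defY} have area $o(\mathcal E)$, and the others have $|z|=o(1)$.

Test the first variation with a squared cutoff times the normal displacement from the graph of $\ell$. This gives the Caccioppoli inequality
\[
\int_{\Sigma\cap B_{8\theta}}|\Pi_y-\Pi_\ell|^2\le C\theta^{-2}\int_{\Sigma\cap B_{16\theta}}(z-\ell)^2+C\sigma(B_8)\le(C\theta^{n+2}+o(1))\mathcal E .
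\]
For small $\theta$ this is a contradiction, which proves \eqref{decay}.

Iteration gives $\mathcal E(\rho)\le C\kappa\rho$. The optimal planes at consecutive scales differ by at most $C\sqrt{\kappa\rho}$. Hence, for $x\in G$ and $\rho\le2$,
\begin{align}\label{tilt}
\int_{\Sigma\cap B_\rho(x)}|\Pi_y-\Pi_x|^2\le C\kappa\rho^{n+1},\qquad|\hat\nu(x)|\le C\sqrt\kappa .
\end{align}
In particular $G\subset Y$.

\emph{Step 2: the linearised equation.} Let $x\in G\cap B_3$, let $p$ be the slope of $\Pi_x$, and let $\rho\le1/20$. A point of $B_\rho(x)$ can violate \eqref{defY} only at radii below $\rho$, by \eqref{tilt} and the definition of $G$. If it violates the first condition, it also does so with $|\Pi_y-\Pi_x|$ in place of $|\hat\nu|$ and $c\gamma$ in place of $\gamma$. Vitali's lemma now gives
\[
\HH^n(\Sigma\cap B_\rho(x)\setminus Y)\le C\kappa\rho^{n+1}+C(\kappa\rho^n)^{1+1/n}\le C\kappa\rho^{n+1}.
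\]
For $\rho\le1/100$ the same bound holds for $|\hat B_\rho(\hat x)\setminus\pi(Y)|$, by \eqref{holes}. It follows that
\begin{align}\label{linear}
\int_{\hat B_\rho(\hat x)}|\nabla h-p|^2\le C\kappa\rho^{n+1},\qquad\Big|\int D\mathbf a(p)\nabla h\cdot\nabla\phi\Big|\le C\kappa\rho^{n+1}\|\nabla\phi\|_\infty
\end{align}
for Lipschitz $\phi$ vanishing outside $\hat B_\rho(\hat x)$. For the second estimate, test the first variation with $\phi\kk$, cut off at distance $2\rho$ above and below $x$. This bounds $\int\mathbf a(\nabla h)\cdot\nabla\phi$, and the first estimate bounds the linearisation error.

\emph{Step 3: gluing.} We follow the construction of \cite{Men}. Take the Whitney cubes of $\R^n\setminus\pi(G)$, with sizes $\rho_j$ and a partition of unity $\phi_j$, and keep those for which $\spt\phi_j$ meets $\hat B_2$. Let $\hat x_j$ be a nearest point of $\pi(G)$, with slope $p_j$. Let $D_j=\hat B_{C\rho_j}(\hat x_j)$, where $C$ is so large that $\frac12D_j$ contains the triples of all neighbouring cubes. Solve
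\[
D\mathbf a(p_j):D^2h_j=0\ \text{ in }D_j,\qquad h_j=h\ \text{ on }\partial D_j .
\]
In \eqref{linear}, take for $\phi$ the solution of $D\mathbf a(p_j):D^2\phi=\sign(h-h_j)$ with zero boundary values; it has $|\nabla\phi|\le C\rho_j$. Together with energy and interior estimates, this gives
\begin{gather*}
\|h-h_j\|_{L^1(D_j)}\le C\kappa\rho_j^{n+2},\qquad\|\nabla(h-h_j)\|^2_{L^2(D_j)}\le C\kappa\rho_j^{n+1},\\
\rho_j^l\,|\nabla^l(\nabla h_j-p_j)|\le C_l\sqrt{\kappa\rho_j}\quad\text{in }\tfrac12D_j .
\end{gather*}
For neighbouring cubes $|p_j-p_k|\le C\sqrt{\kappa\rho_j}$. So
\[
D\mathbf a(p_j):D^2(h_k-h_j)=(D\mathbf a(p_j)-D\mathbf a(p_k)):D^2h_k
\]
is $O(\kappa)$, with gradient $O(\kappa/\rho_j)$. Interior estimates yield $|\nabla^l(h_k-h_j)|\le C\kappa\rho_j^{2-l}$ on $\spt\phi_j$ for $l\le2$.

Define $v=h+\sum_j\phi_j(h_j-h)$. By Poincar\'e's inequality the series converges in $W^{1,2}$. We have $v=h$ on $\pi(G)$ and $|\nabla v|\le C\sqrt\kappa$ almost everywhere. The last estimate of the proposition follows from \eqref{holes}. On the $j$-th cube, $v=h_j+\sum_k\phi_k(h_k-h_j)$, and hence $|\mathcal Mv|\le C\kappa$ off $\pi(G)$.

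Finally, let $\phi$ be supported in a small ball of radius $\rho$, with $|\nabla^l\phi|\le C\rho^{-l}$ for $l\le2$. We claim that $|\int\mathbf a(\nabla v)\cdot\nabla\phi|\le C\kappa\rho^n$. This is clear if the ball misses $\pi(G)$. Otherwise it lies in $\hat B_{2\rho}(\hat x)$ for some $x\in G$. Summing over cubes gives, on this ball,
\[
\int|\nabla v-p|^2\le C\kappa\rho^{n+1},\qquad\int|v-h|\le C\kappa\rho^{n+2}.
\]
The first bound lets us replace $\mathbf a(\nabla v)$ by $D\mathbf a(p)\nabla v$. The second lets us replace $v$ by $h$, after an integration by parts. Then \eqref{linear} proves the claim. Thus the mollifications of the distribution $\mathcal Mv$ are bounded by $C\kappa$. So $|\mathcal Mv|\le C\kappa$, and $v\in W^{2,2}_{loc}$ by elliptic regularity.
\end{proof}

\begin{corollary}\label{CZ}
If $\tau$ is small enough and $\kappa=\tau$ in Proposition \ref{Approx}, then outside a set of area $C\sigma(B_8)$ the set $\Sigma\cap B_1$ lies on the graph of $v$ and has $|A|\le1$.
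\end{corollary}
\begin{proof}
Almost everywhere on $G$ over $\hat B_2$, the sheet and the graph have the same second fundamental form. So \eqref{Gsmall} gives $\int(\mathcal Mv)^2\le C\int|\mathcal Mv|\le C\sigma(B_8)$.

Modify the area integrand outside $\{|p|\le1\}$ so that it is uniformly convex with bounded Hessian. Let $v_0$ be its minimiser in $\hat B_{7/4}$ with boundary values $v$. Then $\|v-v_0\|_{W^{1,2}}\le C\|\mathcal Mv\|_{L^2}$. By interior regularity, $|\nabla v_0|+|D^2v_0|\le C\sqrt\tau\le1/2$ in $\hat B_{3/2}$. There
\[
D\mathbf a(\nabla v):D^2(v-v_0)=\mathcal Mv+O(|\nabla(v-v_0)|),
\]
and the coefficients are close to the identity. Hence $\int_{\hat B_1}|D^2(v-v_0)|^2\le C\sigma(B_8)$. Chebyshev's inequality completes the proof.
\end{proof}

\section{Curvature of the transition layers}\label{sCurv}

We first combine the last two sections into a local estimate.

\begin{proposition}\label{Local}
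There is $\eta_0>0$ such that the following holds. Let $u$ be a slice in $B=B_{1/\eta_0}$ with a potential, let $|s|\le1-b$ be a regular value, and suppose
\[
\e\le\eta_0,\qquad\beta:=m(B)+\int_{M_s^\reg\cap B}|H|\le\eta_0 .
\]
Then outside a set of area $C\beta$, the set $M_s^\reg\cap B_1$ has $|A|\le1$ and is covered by at most $Q+1$ graphs. These are defined over discs of radius between $1$ and $C$, and have slope and mean curvature at most $1$. No graph is needed unless $\HH^n(M_s^\reg\cap B)\ge c$.
\end{proposition}
\begin{proof}
Consider first a sequence as in Theorem \ref{Sep}, and pass to a subsequence along which all the sheets converge. Corollary \ref{CZ} applies to those that converge to the disc. If a sheet converges to zero, the monotonicity formula shows that each of its points in $B_1$ has $\sigma(B_\rho(x))>c\rho^n$ for some $\rho\le1$. Its area in $B_1$ is then at most $C\sigma(B_8)$. In view of \eqref{cut}, the conclusion holds for large $i$, with $\beta$ replaced by $m(B_{10})+\int_{M^\reg\cap B_8}|H|$ and with a constant independent of the sequence. Hence there is $\eta_1>0$ such that it holds whenever the quantity in \eqref{small} is at most $\eta_1$.

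It remains to show that, for small $\eta_0$, this is the case after a rotation and a rescaling of $B_{10L}$ to $B_{10}$, for some $L\in[1,1/(10\eta_0)]$. If not, apply Theorem \ref{Rigid} to counterexamples with $\eta_0\to0$. The limit consists of finitely many horizontal planes, so $L^{-n-2}\int_{B_{10L}}z^2d\mu<\eta_1/2$ for some fixed large $L$. The other terms in \eqref{small} tend to zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Main} and \ref{Graphs}]
At each time use the potential of Proposition \ref{Inter}, with $\varphi=1$ on $B_{13/10}$. By Lemma \ref{Basic}(b), $\int_{-2}^2m_t(B_{13/10})\,dt\le C$. Define
\[
\Gamma_0(t,s)=1+m_t(B_{5/4})+\int_{M^\reg_{t,s}\cap B_{5/4}}|H|+\int_{B_1\cap M_{t,s}\setminus M_{t,s}^\reg}\left(\e^{-1}+|A|\right).
\]
By \eqref{HV} and the coarea formula, the integral of the third term in $s$ is at most $C\int_{B_{5/4}\cap\{|u|\le1-b\}}(|F|+|\nabla\xi|)$. So Lemma \ref{Basic}(b),(c) and \eqref{irregular} give $\iint\Gamma_0\le C$. We show that $\Gamma=C\Gamma_0$ has the required properties.

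Suppose that $4/\eta_0\le K\le\eta_0/\e$, and put $r=1/K$. The set $B_1\cap M_{t,s}\setminus M^\reg_{t,s}$ has area at most $\e\Gamma_0\le r\Gamma_0$. Cover $M_{t,s}^\reg\cap B_1$ by balls $B_r(x_j)$ with $r$-separated centres in $B_1$, and let
\[
\beta_j=r^{1-n}\Big(m_t(B_{r/\eta_0}(x_j))+\int_{M^\reg_{t,s}\cap B_{r/\eta_0}(x_j)}|H|\Big).
\]
The enlarged balls have bounded overlap, so $\sum_jr^n\beta_j\le Cr\Gamma_0$.

If $\beta_j>\eta_0$, we discard all of $M^\reg_{t,s}\cap B_r(x_j)$, which has area at most $Cr^n\beta_j$. Otherwise Proposition \ref{Local} applies. After discarding area $Cr^n\beta_j$, we then have $|A|\le K$ and the required graphs in $B_r(x_j)$. Graphs are needed in at most $CK^n$ of the balls, by \eqref{regular}. This proves both theorems for this range of $K$.

For $K<4/\eta_0$ we discard everything, since $\HH^n(M_{t,s}\cap B_1)\le C\Gamma_0$. For $\eta_0/\e<K\le C/\e$ we use the result for $\eta_0/\e$. For larger $K$, \eqref{regular} shows that $\{|A|>K\}$ misses $M^\reg_{t,s}$, and Chebyshev's inequality applies to the last term of $\Gamma_0$. The $L^p$ estimate follows by integrating in $K$, using the coarea formula and $\e|\nabla u|\le C$.
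\end{proof}

\section{Strong Convergence Theorem}\label{sStrong}

We use two results from the literature.
\begin{itemize}
\item \cite{Ilm,Ton}: We have $\xi^\e\to0$ in $L^1_{loc}$. For almost every $t$, $\alpha^{-1}\mu_t$ is the weight of an integral varifold with $H\in L^2_{loc}(\mu_t)$. By \cite[5.8]{Bra}, $H$ is normal.
\item \cite[Theorems 1 and 2]{Men}, \cite[Theorem 3.1]{Sch}: Such a varifold is covered almost everywhere by countably many $C^2$ hypersurfaces whose mean curvature agrees with $H$; their second fundamental forms define $A$. At almost every point, the tangent plane map is differentiable in the $L^2$ sense, and the height and tilt excesses decay quadratically.
\end{itemize}
Explicitly, take coordinates centred at such a point, with tangent plane $\{z=0\}$ and osculating quadric $z=q(\hat x)$. Then $H(0)=(\Delta q)\kk$ and, for some $k\in\mathbb N$,
\begin{gather}
\int_{B_r}|\nu\otimes\nu-\kk\otimes\kk+\nabla q\otimes\kk+\kk\otimes\nabla q|^2d\mu_t=o(r^{n+2}),\label{Menne}\\
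\int_{B_r}\left(r^{-4}z^2+r^{-2}|\hat\nu|^2+|H|^2\right)d\mu_t\le kr^n\qquad\text{for }r\le1/k .\label{quad}
\end{gather}

Any weak limit $\bar S\,d\mu_tdt$ of $S^\e dx\,dt$ has $\bar S\ge0$ and $\tr\bar S=1$. For almost every $t$ the divergence of $(I-\bar S)\mu_t$ is a measure, and blowing up at a point with a tangent plane gives $\bar S\nu=\nu$. Thus
\begin{align}\label{weak}
S^\e dx\,dt\to\nu\otimes\nu\,d\mu_tdt,\qquad F^\e dx\,dt\to H\,d\mu_tdt .
\end{align}
It suffices to prove Theorem \ref{Strong} along subsequences. By lower semicontinuity we may assume that $\e|\partial_tu^\e|^2dx\,dt\to|H|^2d\mu_tdt+D$ with $D\ge0$. We discard the countably many times that carry $D$-mass. The identity $\frac d{dt}\int\phi\,d\mu_t^\e=\int(\nabla\phi\cdot F-\phi\,\e|\partial_tu|^2)$ then gives
\begin{align}\label{Brakke}
\int\phi\,d\mu_t\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\left(\nabla\phi\cdot H-\phi|H|^2\right)d\mu_tdt-\int_{\{t_1<t<t_2\}}\phi\,dD .
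\end{align}

\subsection{Convergence of the velocities}

\begin{lemma}\label{Mass}
Suppose \eqref{quad} holds at a point where $\mu_t$ has tangent plane $\{z=0\}$ and density $\theta$. Let $r\le1/(20k)$. Let $\phi\in C^2_c(B_{8r})$ satisfy $|\nabla^l\phi|\le Cr^{-l}$ for $l\le2$, and $|\partial_z\phi|\le p/r$ on $\{|z|\le r/4\}$. Then
\[
\Big|\int\phi\,d\mu_t-\theta\int\phi(\hat x,0)\,d\hat x\Big|\le C(k)\left(r^{n+2}+pr^{n+1}\right).
\]
\end{lemma}
\begin{proof}
Let $\phi_1(\hat x)=\phi(r\hat x,0)$, and let $\phi_2$ be a cutoff equal to one on $[-1,1]$ and supported in $[-2,2]$. Put $I(\rho)=\rho^{-n}\int\phi_1(\hat x/\rho)\phi_2(z/\rho)\,d\mu_t$. By the height bound in \eqref{quad}, $\int\phi\,d\mu_t$ differs from $r^nI(r)$ by the stated error. Also $I(0+)=\theta\int\phi_1$.

Let $X=\rho^{-n-1}\phi_1(\hat x/\rho)\phi_2(z/\rho)\,\hat x$. Then $I'(\rho)=-\int\Div X\,d\mu_t+O(\rho)$, where the error comes from $\{|z|\ge\rho\}$. The first variation formula gives $\int\Div X\,d\mu_t=\int(\nu\cdot DX\nu-H\cdot X)\,d\mu_t$. Since $X$ is horizontal and $H$ is normal, this is $O(\rho)$ by \eqref{quad}. We integrate in $\rho$.
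\end{proof}

\begin{proposition}\label{Singular}
The measure $D$ is singular with respect to $d\mu_tdt$.
\end{proposition}
\begin{proof}
Up to a null set, space-time is a countable union of measurable sets $Z$ with the following properties: \eqref{quad} holds on $Z$ with a fixed $k$, the density $\theta$ is constant, and any two tangent planes make an angle below $1/100$. Let $\omega$ be the density of $D$ with respect to $d\mu_tdt$. By differentiation of measures, almost every point of $Z$, taken as the origin, satisfies
\[
|D-\omega_0\,d\mu_tdt|(P_r)+\iint_{P_r}\left(1_{Z^c}+|H-H_0|^2\right)d\mu_tdt=o(r^{n+2}),
\]
where $\omega_0$ and $H_0$ are the values at the origin. We take the tangent plane there horizontal and show that $\omega_0=0$.

Fix $L$ and let $r\to0$. Apply the weighted form of Huisken's monotonicity formula, with weight $z^2$ times a fixed cutoff and kernel centred at $(0,2Lr^2)$. By \eqref{quad} at time zero,
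\begin{align}\label{forward}
\sup_{0<t<Lr^2}\int_{B_{4r}}z^2d\mu_t+\int_0^{Lr^2}\!\!\int_{B_{4r}}|\hat\nu|^2d\mu_tdt\le C(k,L)r^{n+4}.
\end{align}
Let $\phi=\phi_1(\hat x/r)\phi_2(z/r)$, where $\phi_1\in C_c^\infty(\hat B_1)$ is nonnegative with integral one and $\phi_2$ is as above. Write $\nabla\phi=\nabla^\top\phi+\nabla^\perp\phi$. As $H$ is normal,
\[
\nabla\phi\cdot H=\nabla^\perp\phi\cdot(H-H_0)+\nabla\phi\cdot H_0-\nabla^\top\phi\cdot H_0 .
\]
By \eqref{forward}, $\iint|\nabla^\perp\phi|^2=O(r^{n+2})$, so the first term has integral $o(r^{n+2})$. The second is supported in $\{|z|\ge r\}$ and has integral $O(r^{n+3})$. The third has the same integral as $\phi H\cdot H_0$, by the first variation formula. So \eqref{Brakke} gives, uniformly for $0<t<Lr^2$,
\[
\int\phi\,d\mu_t=\int\phi\,d\mu_0-\omega_0\int_0^t\!\!\int\phi\,d\mu_{t'}dt'+o(r^{n+2}).
\]
By Lemma \ref{Mass} at the origin, $\int\phi\,d\mu_t=(\theta+o(1))r^n$, and more precisely
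\begin{align}\label{upper}
\int\phi\,d\mu_t\le\theta r^n+C(k)r^{n+2}-\omega_0\theta r^nt+o(r^{n+2}).
\end{align}

For small $r$ there is therefore a point $(y,t)\in Z$ with $Lr^2/2<t<Lr^2$, $y\in\spt\phi$ and $|z(y)|\le r/4$. Let $p\le1/50$ be the slope of its tangent plane. The integral of $\phi$ over this plane is $r^n\sqrt{1+p^2}$. Within distance $r/4$ of the plane, the normal derivative of $\phi$ is at most $Cp/r$. Lemma \ref{Mass} at $(y,t)$ gives
\[
\int\phi\,d\mu_t\ge\theta r^n(1+p^2/3)-C(k)\left(r^{n+2}+pr^{n+1}\right)\ge\theta r^n-C(k)r^{n+2}.
\]
Comparing with \eqref{upper}, we find $\omega_0\theta L\le C(k)$. Since $L$ is arbitrary, $\omega_0=0$.
\end{proof}

For a continuous vector field $X$, expanding the square and using \eqref{weak} shows that every weak limit of $|V^\e-X|^2\e|\nabla u^\e|^2dx\,dt$ is at most
\begin{align}\label{velocity}
|H-X|^2d\mu_tdt+D .
\end{align}
A weak limit of $\min(1,|V^\e-X|^2)\,\e|\nabla u^\e|^2dx\,dt$ is also at most $d\mu_tdt$. By Proposition \ref{Singular} it is thus at most $|H-X|^2d\mu_tdt$. Taking $X$ close to $H$ in $L^2$, we see that the Young measure of $V^\e$ is the Dirac mass at $H$. Similarly, \eqref{weak} shows that the Young measure of $\nu^\e\otimes\nu^\e$ is the Dirac mass at $\nu\otimes\nu$.

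\subsection{Convergence of the curvatures}

By Lemma \ref{Basic}(d) it suffices to work on $\{|u^\e|\le1-b\}$ for fixed $b$. There $A^\e$ is tight by Theorem \ref{Main}, so along a subsequence it generates a Young measure. We must show that this is concentrated at $A(x_0,t_0)$ for almost every $(x_0,t_0)$.

For almost every $t_0$, the time averages of all the limit measures over shrinking intervals about $t_0$ converge to their slices at $t_0$. The slice of $D$ is singular with respect to $\mu_{t_0}$, and $\mu_t\to\mu_{t_0}$ as $t\to t_0$. Fix such a $t_0$ and a $\mu_{t_0}$-typical point $x_0=0$, with density $\theta$, quadric $q$ and $H_0=(\Delta q)\kk$.

Take radii $r\to0$. For each $r$ choose a sufficiently short interval $I$ centred at $t_0$, and then a sufficiently small $\e$. Consider the slices $u^\e(rx,t)$ in $B_{30}$, and write $\mathbb E$ for the average over $t\in I$. By differentiation of measures, it is enough to prove that
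\begin{align}\label{goal}
A/r\to D^2q\otimes\kk\quad\text{in measure on the level sets in }B_1,\text{ on average over }(t,s).
\end{align}
Let $\mu_*=\theta\HH^n\llcorner\{z=0\}$ and $N_r=\kk\otimes\kk-r(\nabla q\otimes\kk+\kk\otimes\nabla q)$. With $\|\cdot\|$ the norm dual to $C^2_c(B_{30})$, define for each slice
\begin{align*}
X_1^2&=\int_{B_{30}}\left(z^2e+\e|\hat\nabla u|^2+|\xi|\right)+\mathcal W(B_{30})+\|\mu-\mu_*\|^2,\\
X_2^2&=\int_{B_{30}}\left(|\nu\otimes\nu-N_r|^2+|V-rH_0|^2\right)\e|\nabla u|^2+\int_{B_{30}}|\xi|+\e .
\end{align*}
By \eqref{Menne}--\eqref{weak}, Lemma \ref{Mass} and \eqref{velocity}, we can arrange that
\begin{align}\label{orders}
\mathbb EX_1^2=O(r^2),\qquad\mathbb EX_2^2=o(r^2),
\end{align}
both on $I$ and on the doubled interval.

\begin{proposition}\label{NoInter}
The slices have potentials for which $\mathbb E\,m(B_{10})=o(r)$.
\end{proposition}
\begin{proof}
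Let $\varphi\in C_c^\infty(B_{30},[0,1])$ equal one on $B_{20}$, and set
\[
U=\Delta^{-1}\big(\varphi(\tr\tilde S-\mu_*)\big)+\theta|z|/2 .
\]
In $B_{20}$ this differs from the potential of Proposition \ref{Inter} by a fixed harmonic function. At times when $\mathcal W(B_{30})>1$, that proposition gives $m(B_{10})\le CX_1^2$. At all other times, \eqref{trace} and \eqref{Rellich} bound $E$ in $L^6(B_{18})$ and in $L^3(\mu\llcorner B_{18})$. We consider such a time.

For $i\le n$,
\[
\Delta\partial_iU=\partial_j(\varphi\tilde S_{ij})+\varphi F_i-S_{ij}\partial_j\varphi+(\mu-\mu_*)\partial_i\varphi .
\]
We apply \eqref{trace} to the first three terms. The last is supported outside $B_{20}$, where the kernel is smooth. Similarly, to estimate $\partial_zU$ on $\{|z|>9\}$, we split the source with a cutoff between $|z|=7$ and $|z|=8$, and apply \eqref{trace} to the outer part. With $E_*=\frac\theta2\sign(z)\kk$, this gives
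\begin{align}\label{Esmall}
\|\hat E\|_{L^2(B_{18})}+\|E-E_*\|_{L^2(B_{18}\cap\{|z|>9\})}\le CX_1 .
\end{align}
By compactness, we also have $E\to E_*$ in $L^2(B_{18})$ as $X_1\to0$.

Use \eqref{id3} with $N=\tilde S$ and $\psi=\psi_1(|\hat x|)\psi_1(|z|)$, where $\psi_1$ is a cutoff equal to one on $[0,10]$ and to zero beyond $11$. Then $\partial_z\psi$ is supported in $\{|z|\ge10\}$, where $\mu$ has mass at most $X_1^2$. We estimate the three terms on the right of \eqref{id3}.

Expand $E$ about $E_*$ on the support of $\partial_z\psi$. The constant terms integrate to zero on each half-space, so by \eqref{Esmall},
\[
\int D^2\psi(E,E)=\theta\int\sign(z)\nabla\partial_z\psi\cdot E+O(X_1^2)=-\theta\int\sign(z)\,\partial_z\psi\,\Delta U+O(X_1^2)=O(X_1^2).
\]
In the other two terms, replace $\tilde S$ by $N_r\Delta U$ and $F$ by $rH_0\Delta U$. The error is $O(X_2)$. The terms containing $\partial_z\psi$ are $O(X_1^{4/3})$ by H\"older's inequality. With $\tilde\psi=\nabla q\cdot\hat\nabla\psi+\psi\Delta q$, what remains is $-2r$ times
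\[
\int\tilde\psi\,\partial_zU\,\Delta U=\int\tfrac12\partial_z\tilde\psi\,|E|^2-\partial_zU\,\nabla\tilde\psi\cdot E .
\]
This integral is bounded. As $X_1\to0$ it tends to $-\frac{\theta^2}8\int\partial_z\tilde\psi=0$. The proposition now follows from \eqref{sign} and \eqref{orders} by averaging in time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Strong}]
Only \eqref{goal} remains. Proposition \ref{NoInter} on the doubled interval and Lemma \ref{Basic}(c) give $\mathbb E\int_{B_8\cap\{|u|\le1-b\}}|\nabla\xi|=o(r)$. We combine this with \eqref{HV}, \eqref{orders}, the coarea formula and Chebyshev's inequality. Outside a vanishing proportion of pairs $(t,s)$, we obtain $X_1\to0$ and
\[
m(B_{10})+\int_{M^\reg\cap B_8}|H-rH_0|+\Big(\int_{M^\reg\cap B_8}|\nu\otimes\nu-N_r|^2\Big)^{1/2}=o(r).
\]
By \eqref{regular} and \eqref{irregular}, it suffices to prove the convergence in \eqref{goal} on $M^\reg$, along an arbitrary sequence of such pairs.

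Theorem \ref{Sep} applies to this sequence. The discarded set and the sheets converging to zero have area $o(1)$ in $B_1$. Let $\Sigma$ be a sheet converging to the disc. Then
\[
\sigma\le r|H_0|\,\HH^n\llcorner\Sigma+\sigma',\qquad\sigma'(B_8)=o(r).
\]
Apply Proposition \ref{Approx} with $\kappa=C_1r$, where $C_1$ is large depending on $H_0$. At a point of $\Sigma\cap B_4\setminus G$, some ball has $\sigma'(B_\rho)>\kappa\rho^n/2$. Hence $\HH^n(\Sigma\cap B_4\setminus G)\to0$. It follows that $\mathcal Mv/r$ is bounded and tends to $\Delta q$ in $L^1(\hat B_2)$, and so in $L^2(\hat B_2)$. It also follows that $\|v-h\|_{L^1(\hat B_2)}=o(r)$.

By \eqref{badarea} and \eqref{holes}, $|\hat B_2\setminus\pi(Y)|=o(r)$. The bound on $\nu\otimes\nu-N_r$ then gives $\|\nabla h-r\nabla q\|_{L^1(\hat B_2)}=o(r)$. So for suitable constants $c_r$, the functions $w=(v-c_r)/r-q$ tend to zero in $L^1(\hat B_2)$. Since $\nabla v\to0$ uniformly, we also have $D\mathbf a(\nabla v):D^2w\to0$ in $L^2(\hat B_2)$. The interior $W^{2,2}$ estimate gives $D^2v/r\to D^2q$ in $L^2(\hat B_1)$. Almost everywhere on $G\cap B_1$, the sheet has the same second fundamental form as the graph of $v$. This proves \eqref{goal}.
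\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{Basic}]
(a) The derivative bounds are interior parabolic estimates. For the discrepancy we localise Modica's argument \cite{Mod}, with a concave correction as in \cite{HT}. Rescale so that $\e=1$, and work in $P_L$, where $L=15/(8\e)$ in terms of the original parameter. For a large constant $K$ put
\[
\delta=K\left(\frac{L^2}{(L^2-|x|^2)^2}+\frac1{t+L^2}\right),
\]
so that $|\nabla\delta|\le CK^{-1/2}\delta^{3/2}$ and $|(\partial_t-\Delta)\delta|\le CK^{-1}\delta^2$. The function $\Xi=\xi-\delta(2-u^2)$ satisfies
\[
(\partial_t-\Delta)\Xi=-|D^2u|^2+W'^2-2\delta uW'-2\delta|\nabla u|^2-4u\nabla\delta\cdot\nabla u-(2-u^2)(\partial_t-\Delta)\delta .
\]
Suppose that it has a positive maximum. At that point $|\nabla u|^2\ge(1-u^2)^2+2\delta$ and $D^2u\nabla u=(W'-2\delta u)\nabla u+(2-u^2)\nabla\delta$. Therefore
\[
0\le2\delta uW'-2\delta|\nabla u|^2+4|W'-2\delta u|\frac{|\nabla\delta|}{|\nabla u|}+4|\nabla\delta||\nabla u|+2|(\partial_t-\Delta)\delta| .
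\]
As $W'=-2u(1-u^2)$, the first two terms add up to at most $-\delta(1-u^2+|\nabla u|^2)$. The others are at most $CK^{-1/2}\delta(1-u^2+|\nabla u|^2)$. For large $K$ this is impossible. So $\xi\le2\delta$, which is the claim after scaling back.

(b) Let $\zeta$ be a cutoff supported in $B_{7/4}$ and equal to one on $B_{13/8}$. Let $\Phi$ be the $n$-dimensional backward heat kernel centred at $(y,t')$, with $y\in B_{3/2}$. The weighted monotonicity formula \cite[Theorem 4.1]{NW} and (a) give
\[
\frac d{dt}\int\zeta\Phi\,d\mu_t\le\int\frac{\zeta\Phi\,\xi}{2(t'-t)}\,dx+C\Lambda\le C(t'-t)^{-1/2}+C .
\]
Integrating from $t=-3$ to $t=t'-\rho^2$ gives the density bound. The second bound follows from $\frac d{dt}\int\zeta^2d\mu_t\le-\frac12\int\zeta^2f^2/\e+C\Lambda$.

(c) Rescale so that $\e=1$. On a cylinder of fixed small size about a point with $|u|\le1-b$, we have $e\ge c$, and $w=\tanh^{-1}u$ has bounded derivatives of all orders. Put $p=1-|\nabla w|^2$, so that $\xi=-W(u)p$. Then $(\partial_t-\Delta)w=2up$, and
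\[
(\partial_t-\Delta)p+4\nabla w\cdot\nabla(up)=2|D^2w|^2 .
\]
Testing with a cutoff bounds $\iint|D^2w|^2$ on a smaller cylinder by $C\iint|p|$. The interior $L^1$ gradient estimate for linear parabolic equations then bounds $\iint|\nabla p|$, on a still smaller cylinder, by $C\iint|p|$. We sum over a cover with bounded overlap and scale back.

(d) We argue as in \cite{RS}. Let $g(u)=W'(u)$ for $|u|\ge1-b'$, and extend $g$ linearly in between. Then $gW'\ge g^2$. Also $g'\ge1$ for $|u|>1-b'$, and $g'\ge-4b'$ elsewhere. Integration by parts gives
\[
\int\zeta^2\left(g'\e|\nabla u|^2+gW'/\e\right)=-\int\zeta^2fg-2\int\e g\zeta\nabla\zeta\cdot\nabla u .
\]
By Young's inequality, the right hand side is at most $\int(\zeta^2g^2/\e+\e\zeta^2f^2+2\e^3|\nabla\zeta|^2|\nabla u|^2)$. This proves (d).
\end{proof}

\end{document}
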